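\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\up}{{\uparrow}}
\newcommand{\sump}{\sideset{}{'}\sum}

\begin{document}

\title[Approximating $L^2$ Betti numbers over graphs of groups]
{Approximating $L^2$ invariants of covering spaces:
from amenable groups to graphs of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$L^2$ Betti numbers, approximation theorems, amenable groups,
groups acting on trees, Sylvester rank functions}

\begin{abstract}
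We prove L\"uck's approximation conjecture for every covering space whose
group is built from amenable groups by extensions, directed unions,
amalgamated products and HNN extensions. Nothing is assumed about the
approximating groups, the amalgamated subgroups or the torsion, and complex
coefficients are allowed. For the same groups we prove L\"uck's conjecture on
twisted $L^2$ Betti numbers and the algebraic eigenvalue conjecture.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a finite connected simplicial complex with fundamental group
$\Gamma$. A normal subgroup $R$ of $\Gamma$ determines a normal covering $Y$ of
$X$ with group $\pi=\Gamma/R$. Write $b^j_{(2)}(Y:\pi)$ for its $L^2$ Betti
numbers, and $F_j(\lambda)$ for the spectral density function of its
combinatorial Laplacian in degree $j$. Let $Y_m$ be further normal coverings of
$X$, with corresponding data $R_m$, $\pi_m$ and $F_{j,m}$. We say that $Y_m$
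\emph{converges} to $Y$ if each $\gamma\in R$ lies in $R_m$ for all large $m$,
and each $\gamma\notin R$ lies outside $R_m$ for all large $m$. This happens,
for instance, when the $R_m$ decrease and have intersection $R$. The
approximation conjecture asserts that the $L^2$ Betti numbers of $Y_m$ then
converge to those of $Y$.

Let $\HH$ be the smallest class of countable groups that contains the amenable
groups and has the following properties.

(1) It is closed under extensions.

(2) It is closed under directed unions.

(3) It contains every group that acts on a tree, without inversions, with all
vertex stabilizers in $\HH$.

Thus $\HH$ is closed under amalgamated products and HNN extensions over
arbitrary subgroups. Our first main result is

\begin{theorem}[Approximation Theorem]\label{A}
Suppose that $\pi$ belongs to $\HH$, or more generally that $\pi$ has a
virtually locally indicable normal subgroup with quotient in $\HH$. Then for
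every sequence of normal coverings $Y_m$ converging to $Y$,
$$
\lim_{m\to\infty}b^j_{(2)}(Y_m:\pi_m)=b^j_{(2)}(Y:\pi)
\quad\text{for all } j\ge0.
$$
Moreover, $F_{j,m}$ converges to $F_j$ uniformly on $[0,\infty)$.
\end{theorem}

Theorem \ref{tracial} gives the version for matrices over $\C\Gamma$ and for
approximations inside arbitrary finite von Neumann algebras.

\smallskip
\noindent{\bf Remarks.} L\"uck \cite{L1} proved the approximation theorem for
finite $\pi_m$. Dodziuk and Mathai \cite{DM} proved its analogue for F\o{}lner
exhaustions of amenable coverings, and showed that such coverings are of
determinant class. These results were extended in \cite{Sc,DLMSY,El,ES}, and
Jaikin-Zapirain \cite{J2} settled the case of sofic $\pi_m$ with complex
coefficients. In this line of work the hypothesis falls on the
\emph{approximating} spaces, and for integer matrices small eigenvalues are
controlled by a lower bound for determinants. That bound is now known to fail
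for general groups \cite{O}. With no hypothesis on the $\pi_m$, the conjecture
was proved for free $\pi$ in \cite{J1}, and for virtually locally indicable
$\pi$ by Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL}. We use \cite{JL} only
to pass from $\HH$ to the more general groups in Theorem \ref{A}.

The class $\HH$ is closed under subgroups, by induction on its construction.
It contains Linnell's class $\mathcal C$ \cite{Li} with no bound on torsion,
amenable-by-free groups, and restricted wreath products of its members. It
also contains one-relator groups, virtually special groups, Higman's group,
the groups $SL_2(\mathbb Z[1/n])$, and lattices in products of locally finite
trees. Many of these groups are not virtually locally indicable, and some have
irrational $L^2$ Betti numbers.

We deduce Theorem \ref{A} from a statement in which no sequence appears. Let
$\rk_G$ be the von Neumann rank of matrices over $\C G$. It is a Sylvester rank
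function (see Section 1). Call a countable group $Q$ \emph{tight} if the
following holds for every epimorphism of countable groups $G\to Q$, with kernel
$N$: a Sylvester rank function $\rho$ on $\C G$ that satisfies $\rho\ge\rk_G$
and agrees with $\rk_G$ on matrices over $\C N$ is equal to $\rk_G$.

\begin{theorem}[Permanence Theorem]\label{B}
Amenable groups are tight, and the class of tight groups has properties
{\rm(1)}, {\rm(2)} and {\rm(3)}. In particular, every group in $\HH$ is tight.
\end{theorem}

The substance is (3). The method also applies to two other conjectures. For a
finite dimensional complex representation $V$ of $G$, L\"uck \cite{L3} asked
whether twisting by $V$ multiplies $L^2$ Betti numbers by $\dim_\C V$. The
algebraic eigenvalue conjecture comes from \cite{DLMSY}. Both are known for
sofic groups \cite{BJ,J2} and for locally indicable groups \cite{KS,JL}.

\begin{theorem}[Twisting Theorem]\label{C}
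Let $G\in\HH$, and let $M$ be a finitely presented $\C G$-module. For every
finite dimensional complex representation $V$ of $G$ and every field
automorphism $\theta$ of $\C$, the von Neumann dimensions satisfy
$$
\dim(V\otimes M^\theta)=\dim_\C V\cdot\dim M.
$$
The $\ell^2$ eigenvalues of a square matrix over $\overline{\mathbb Q}G$ are
algebraic numbers.
\end{theorem}

Here $G$ acts diagonally on the tensor product, and $M^\theta$ is obtained by
applying $\theta$ to the coefficients of a presentation matrix of $M$.

The closest earlier work on trees is that of Linnell \cite{Li} on free groups
and of S\'anchez-Peralta \cite{SP} on graphs of groups with finite edge groups,
both directed at the Atiyah conjecture. We express a von Neumann dimension as
the maximum of an Euler characteristic over families of Hilbert modules
attached to the edges of the tree. Such a formula descends from Linnell's
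argument and has relatives in free probability \cite{BBL,ACSY}. When edge
groups are infinite, these Hilbert modules need not be defined by equations
over the group ring, and so say nothing directly about the $\pi_m$. We replace
them by modules that are so defined, using filtrations in the manner of Harder
and Narasimhan \cite{HN}. Such filtrations classically descend because they are
Galois invariant. In our setting the role of the Galois group is played by the
permutations of infinitely many amalgamated copies of a vertex group. We also
borrow the Mayer--Vietoris presentations of Waldhausen \cite{W}. The function
$d$ of Section 2 is modelled on the inner rank of Cohn and Schofield
\cite{Scho} and on Friedman's maximum excess \cite{Fr}.

Section 1 collects the facts we need on dimensions and filtrations, and treats
amenable groups. Section 2 contains the main technical theorem, on groups acting
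on trees. Theorems \ref{A} and \ref{B} are proved in Section 3, and Theorem
\ref{C} in Section 4.

\section{Preliminaries}

All groups are countable and all modules are left modules. Matrices act on row
vectors from the right.

A \emph{Sylvester rank function} on $\C G$ assigns a number $\rho(A)\ge0$ to
each matrix $A$, so that $\rho(0)=0$, $\rho(1)=1$,
$\rho(AB)\le\min\{\rho(A),\rho(B)\}$, and
$$
\rho\begin{pmatrix}A&C\\0&B\end{pmatrix}\ge\rho(A)+\rho(B),
\quad\text{with equality if } C=0.
$$
If $A$ has $k$ columns and $B$ has $k$ rows, elementary operations on
$\left(\begin{smallmatrix}A&0\\ I&B\end{smallmatrix}\right)$ give
\begin{equation}\label{syl}
\rho(AB)\ge\rho(A)+\rho(B)-k.
\end{equation}
For a module $M$ presented by an $n\times l$ matrix $T$, put
$\dim_\rho M=l-\rho(T)$. By Malcolmson \cite{Ma} (see also
\cite[Section 2]{JL}), this is a bijection from Sylvester rank functions to
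\emph{Sylvester dimension functions}. These are the nonnegative functions
$\delta$ on isomorphism classes of finitely presented modules that are additive
on direct sums, have $\delta(\C G)=1$, and satisfy
\begin{equation}\label{ax}
\delta(M_3)\le\delta(M_2)\le\delta(M_1)+\delta(M_3)
\end{equation}
whenever $M_1\to M_2\to M_3\to0$ is exact.

For a module $P$ presented by $T$, let
$P^{(2)}=\ell^2(G)^l/\overline{\ell^2(G)^nT}$, and let $\dim P$ be the von
Neumann dimension of this Hilbert module. Then $\dim$ is the dimension function
corresponding to $\rk_G$. A homomorphism $f$ induces a bounded operator
$f^{(2)}$.

A \emph{subspace} of $P^{(2)}$ will always be closed and $G$-invariant, and
sums and images are always replaced by their closures. Subspaces correspond to
finitely generated submodules of $\mathcal U(G)\otimes_{\C G}P$, where
$\mathcal U(G)$ is the algebra of affiliated operators. Finitely generated
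projective $\mathcal U(G)$-modules form an abelian category on which the
dimension is additive and faithful \cite[Chapters 6 and 8]{L2}. We may
therefore compute with kernels, images and dimensions as in linear algebra,
and exactness will be understood in this category. The functor
$P\mapsto P^{(2)}$ preserves cokernels and pushouts. The dimension is
continuous along monotone sequences of subspaces, and
$$
\dist(W,W')=\dim W+\dim W'-2\dim(W\cap W')
$$
is a complete metric. Dimension, sum, intersection and image are Lipschitz for
this metric.

For $H\le G$ and a finitely presented $\C H$-module $P$, we write
$P\up G=\C G\otimes_{\C H}P$. A subspace $W$ of $P^{(2)}$ induces a subspace
$W\up G$ of $(P\up G)^{(2)}$, the Hilbert sum of its translates. Induction
preserves dimensions, sums and intersections.

\begin{definition}
A subspace of $P^{(2)}$ is \emph{algebraic} if it is the kernel of $f^{(2)}$
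for a homomorphism $f:P\to P'$ of finitely presented modules. We denote by
$\LL(P)$ the closure of the set of algebraic subspaces for the metric $\dist$.
\end{definition}

The subspaces $0$ and $P^{(2)}$ are algebraic, and so is the subspace generated
by an element of $P$. Let $W_i=\ker f_i^{(2)}$ for $i=1,2$. Then $W_1\cap W_2$
is the kernel associated with $(f_1,f_2)$, and $W_1+W_2$ is the kernel
associated with the map from $P$ to the pushout of $f_1$ and $f_2$. Similarly,
composition and pushout show that preimages and images of algebraic subspaces
under module homomorphisms are algebraic. Induction also preserves algebraic
subspaces. In particular, $\LL(P)$ is a closed sublattice of the lattice of all
subspaces.

The next lemma compares an arbitrary subspace with the members of such a
sublattice.

\begin{lemma}\label{HN}
Let $\LL$ be a closed sublattice of the subspaces of $P^{(2)}$ containing $0$
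and $P^{(2)}$. For every subspace $W$ and every $\lambda\in(0,1)$, the function
$$
\varphi_{W,\lambda}(L)=\dim(L\cap W)-\lambda\dim L
$$
has a largest maximizer $W(\lambda)$ on $\LL$. Moreover:
\begin{itemize}
\item[(1)] If $W'\subset W$ and $\lambda'\ge\lambda$, then
$W'(\lambda')\subset W(\lambda)$. If $K\in\LL$, then $K(\lambda)=K$.
\item[(2)] $\dim W=\int_0^1\dim W(\lambda)\,d\lambda$.
\item[(3)] $\dim(W\cap K)\le\int_0^1\dim(W(\lambda)\cap K)\,d\lambda$ for
$K\in\LL$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_{W,\lambda}$ and $\mu(\lambda)=\sup_\LL\varphi$. Since
$(L+L')\cap W$ contains $(L\cap W)+(L'\cap W)$, we have
\begin{equation}\label{super}
\varphi(L+L')+\varphi(L\cap L')\ge\varphi(L)+\varphi(L').
\end{equation}
Hence the defect $\mu(\lambda)-\varphi$ is subadditive under sums. Choose $L_k$
with defect at most $2^{-k}$. Then $\sum_{k\ge i}L_k$ belongs to $\LL$ and has
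defect at most $2^{1-i}$. The intersection of these subspaces over $i$ is a
maximizer. Finite sums and increasing limits of maximizers are maximizers, so
there is one of largest dimension, and it contains all the others.

For (1), put $L=W(\lambda)$ and $L'=W'(\lambda')$. The quotient
$(L'\cap W')/(L\cap L'\cap W')$ injects into $(L'\cap W)/(L\cap L'\cap W)$.
Therefore
$$
\varphi(L')-\varphi(L\cap L')\ge
\varphi_{W',\lambda'}(L')-\varphi_{W',\lambda'}(L\cap L')\ge0.
$$
By (\ref{super}), $L+L'$ maximizes $\varphi$, and so $L'\subset L$. For
$K\in\LL$ we have $\varphi_{K,\lambda}(L)\le(1-\lambda)\dim K$, with equality
only for $L=K$.

The function $\mu$ is convex and Lipschitz on $[0,1]$, with $\mu(0)=\dim W$ and
$\mu(1)=0$. Its derivative is $-\dim W(\lambda)$ wherever it exists. This gives
(2). For (3), apply (2) to $W\cap K$, and note that
$(W\cap K)(\lambda)\subset W(\lambda)\cap K$ by (1).
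\end{proof}

Unless we say otherwise, $W(\lambda)$ is formed in $\LL(P)$. For subspaces
$W_i$ of $P_i^{(2)}$,
\begin{equation}\label{dsum}
(W_1\oplus W_2)(\lambda)=W_1(\lambda)\oplus W_2(\lambda)
\quad\text{for almost all }\lambda.
\end{equation}
Indeed, the members of $\LL(P_1\oplus P_2)$ contained in $P_i^{(2)}$ are
exactly those of $\LL(P_i)$. So (1) shows that the left side contains the right
side, and (2) shows that their dimensions have the same integral.

\subsection{Amenable groups}
Let $G\to Q$ be an epimorphism with kernel $N$, and let $T$ be an $n\times l$
matrix over $\C G$. Let $\Sigma\subset Q$ be a finite set containing $1$ and
the image of the support of $T$. For a finite set $F\subset Q$, let $G_F$ be
its preimage in $G$. Then $T$ restricts to a map of free $\C N$-modules
$$
T_F:\C[G_F]^n\longrightarrow\C[G_{F\Sigma}]^l.
$$
Choosing coset representatives makes $T_F$ a matrix over $\C N$. The basis
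vectors of its domain and target are the rows of matrices $J$ and $J'$ over
$\C G$, and $JT=T_FJ'$.

The following lemma uses the F\o{}lner argument familiar from
\cite{CG,DM,El}.

\begin{lemma}\label{amen}
Suppose that $Q$ is amenable. Along a right F\o{}lner sequence of sets $F$,
\begin{equation}\label{fol}
\dim_G\ker T^{(2)}=\lim\frac{\dim_N\ker T_F^{(2)}}{|F|}.
\end{equation}
Furthermore, $Q$ is tight.
\end{lemma}

\begin{proof}
Let $E_F$ be the projection of $\ell^2(G)^n$ onto $\ell^2(G_F)^n$. If $p$ is
the projection onto a $G$-invariant subspace $U$, then $E_FpE_F$ has $N$-trace
$|F|\dim_GU$. Consequently,
\begin{equation}\label{window}
\dim_N\big(U\cap\ell^2(G_F)^n\big)\le|F|\dim_GU\le\dim_N E_F(U).
\end{equation}
Put $Z=\ker T^{(2)}$ and $Z_F=Z\cap\ell^2(G_F)^n=\ker T_F^{(2)}$. For
$\xi\in Z$, the vector $(E_F\xi)T$ is supported over
$\partial F=F\Sigma\cap(Q\setminus F)\Sigma$. Hence
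$\dim_NE_F(Z)\le\dim_NZ_F+l|\partial F|$. Since $|\partial F|/|F|\to0$,
(\ref{window}) gives (\ref{fol}).

Now let $\rho\ge\rk_G$ agree with $\rk_G$ over $\C N$. Consider the block row
$B=(T_F\ \ J)$. The product of $B$ with $\operatorname{diag}(I,T)$ equals
$T_F\,(I\ \ J')$, so its $\rho$-rank is at most $\rho(T_F)$. By (\ref{syl}),
$$
\rho(T)\le n-\rho(B)+\rho(T_F)\le n-\rk_G(B)+\rk_G(T_F).
$$
Let $U\subset\ell^2(G)^n$ be the image under $J$ of the kernel of $T_F$, now
acting over $\ell^2(G)$. Then $\dim_GU=\rk_G(B)-\rk_G(T_F)$, and $U$ contains
$Z_F$. By (\ref{window}), $\rho(T)\le n-\dim_NZ_F/|F|$. Passing to the limit
gives $\rho(T)\le\rk_G(T)$.
\end{proof}

\section{Main Technical Theorem}

In this section $G$ acts without inversions on a tree $\TT$. Fix an invariant
orientation. A \emph{cell} is a vertex or an edge, and $G_\sigma$ denotes the
stabilizer of the cell $\sigma$.

\begin{theorem}\label{tech}\leavevmode
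\begin{itemize}
\item[(1)] Among the Sylvester dimension functions on $\C G$ that agree with
$\dim$ on all modules induced from vertex stabilizers, there is a least one,
$d$.
\item[(2)] Let $N$ be a normal subgroup of $G$ acting trivially on $\TT$.
Suppose that for each edge $e$ and each endpoint $v$ of $e$, either $G_e=G_v$,
or the amalgamated product of infinitely many copies of $G_v/N$ over $G_e/N$ is
tight. Then $d=\dim$.
\end{itemize}
\end{theorem}

The proof occupies the rest of the section. We begin by presenting modules on
the tree.

A \emph{system} $S$ consists of a vector space $S_\sigma$ for each cell, a
linear map $\iota_{e,v}:S_e\to S_v$ for each endpoint $v$ of an edge $e$, and
an action of $G$ by isomorphisms $S_\sigma\to S_{g\sigma}$ compatible with
these maps. We require $S_\sigma$ to be finitely presented over $\C G_\sigma$,
and zero outside finitely many orbits of cells. Define
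$$
\partial:\bigoplus_eS_e\longrightarrow\bigoplus_vS_v,\qquad
\partial s=\iota_{e,w}s-\iota_{e,v}s
$$
for $s\in S_e$ and $e$ oriented from $v$ to $w$. Both direct sums are finite
sums of induced modules, so $H_0(S)=\coker\partial$ is finitely presented over
$\C G$. Every element of every $S_\sigma$ has a \emph{class} in $H_0(S)$; for
an edge, take the class of its image at either endpoint. Cokernels of morphisms
of systems are formed cell by cell, and $H_0$ preserves them.

A prime on a sum will mean that it runs over representatives of the $G$-orbits.
Dimensions at a cell are taken over its stabilizer. Put
$$
\chi(S)=\sump_v\dim S_v-\sump_e\dim S_e.
$$
A \emph{subsystem} $W$ is a $G$-invariant family of subspaces
$W_\sigma\subset S_\sigma^{(2)}$ with $\iota_{e,v}W_e\subset W_v$. Define
$\chi(W)$ by the same formula. Call $W$ algebraic if every $W_\sigma$ is
algebraic, and set
$$
d(S)=\sup\{\chi(S)-\chi(W): W\text{ an algebraic subsystem of }S\}.
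$$

For a vertex $v$, put $S_{(v)}=\bigoplus_{e\ni v}S_e$, and let
$W_{(v)}\subset S_{(v)}^{(2)}$ be the Hilbert sum of the $W_e$. These are the
finite direct sums of $S_e\up G_v$ and of $W_e\up G_v$, respectively, over the
$G_v$-orbits of edges at $v$. Each $G$-orbit of edges occurs twice as $v$ runs
through orbit representatives. In particular,
\begin{equation}\label{twice}
\sump_v\dim W_{(v)}=2\sump_e\dim W_e.
\end{equation}

\begin{lemma}\label{analytic}
One has $\dim H_0(S)=\max_W\big(\chi(S)-\chi(W)\big)$, where $W$ ranges over
all subsystems. In particular, $0\le d(S)\le\dim H_0(S)$.
\end{lemma}

\begin{proof}
Put $M=H_0(S)$. For a subsystem $W$, the map $\partial$ induces a bounded
operator between Hilbert sums,
$$
\partial_W:\bigoplus_eS_e^{(2)}/W_e\longrightarrow\bigoplus_vS_v^{(2)}/W_v.
$$
Its cokernel is a quotient of $M^{(2)}$. Hence $\dim M\ge\chi(S)-\chi(W)$.

Now take $W_\sigma$ to be the kernel of $S_\sigma^{(2)}\to M^{(2)}$. The
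cokernel of $\partial_W$ is then $M^{(2)}$, and it suffices to prove that
$\partial_W$ is injective. Suppose that $\partial_Wc=0$, and let $e$ be an edge
with endpoint $v$. Let $c^+$ be the restriction of $c$ to the edges of the
component of $\TT\setminus e$ containing $v$. The component of a boundary at a
vertex depends only on the edges at that vertex. Thus $\partial_Wc^+$ is
supported at $v$, where it equals $\pm\iota_{e,v}c_e$. It follows that $c_e$
maps to zero in $M^{(2)}$. By the choice of $W_e$, we have $c_e=0$.

Finally, $d(S)\ge0$ because we may take $W_\sigma=S_\sigma^{(2)}$.
\end{proof}

\begin{lemma}\label{exact}
If $S^1\to S^2\to S^3\to0$ is an exact sequence of systems, then
$$
d(S^3)\le d(S^2)\le d(S^1)+d(S^3).
$$
The function $d$ is additive on direct sums. If a morphism $S'\to S$ is
surjective on $H_0$, then $d(S)\le d(S')$.
\end{lemma}

\begin{proof}
The first inequality follows by pulling back subsystems. For the second, let
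$W$ be an algebraic subsystem of $S^2$, with preimage $W^1$ and image $W^3$.
These are algebraic, and at each cell we have an exact sequence
$$
0\to(S^1_\sigma)^{(2)}/W^1_\sigma\to(S^2_\sigma)^{(2)}/W_\sigma
\to(S^3_\sigma)^{(2)}/W^3_\sigma\to0.
$$
So $\chi(S^2)-\chi(W)\le d(S^1)+d(S^3)$. This also gives subadditivity on direct
sums, and the reverse inequality follows by adding subsystems. For the last
assertion, the cokernel of $S'\to S$ has $H_0=0$, and hence $d=0$ by Lemma
\ref{analytic}.
\end{proof}

\begin{lemma}\label{lift}
Let $h:H_0(S')\to H_0(S)$ be a module homomorphism. There is a morphism
$S\to S^+$, inducing an isomorphism on $H_0$, such that $d(S^+)=d(S)$ and $h$
is induced by a morphism $S'\to S^+$.
\end{lemma}

\begin{proof}
We modify $S$ by two kinds of moves, always performed equivariantly. Neither
changes $H_0$, so neither increases $d$, by Lemma \ref{exact}. We check that
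neither decreases it.

\emph{Expansion.} Given an edge $e$ with endpoints $v,w$ and an element
$s\in S_v$, adjoin a free generator $b$ to $S_w$, and a free generator $a$ to
$S_e$ with $\iota_{e,v}a=s$ and $\iota_{e,w}a=b$. This leaves $\chi(S)$
unchanged. An algebraic subsystem $W$ of the old system is one of the new
system, with the same $\chi(W)$. So $d$ does not decrease.

\emph{Reduction.} Given $s\in S_\sigma$ whose class is zero, divide $S$ by the
translates of $s$ and, if $\sigma$ is an edge, by their images at the vertices.
It suffices to show that every algebraic subsystem $W$ lies in an algebraic
subsystem $W^+$ that contains $s$ and has $\chi(W^+)\le\chi(W)$. Here we
identify an element with its image in the completion.

We use the following observation. Suppose that $c\in S_e$ and that
$\iota_{e,w}c\in W_w$ for one endpoint $w$. Let $W^+$ be the subsystem generated
by $W$ and $c$. It is algebraic. The edge sum in $\chi$ increases by
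$t=\dim W_e^+-\dim W_e$. The end of $e$ at $w$ adds nothing to the vertex sum,
and the other end adds at most $\dim\big((W_e^+/W_e)\up G_{w'}\big)=t$, where
$w'$ is the other endpoint. Thus $\chi(W^+)\le\chi(W)$.

Suppose first that $\sigma=v$ is a vertex. Then $s=\partial c$ for a chain $c$
supported on a finite subtree containing $v$. We show by induction on the size
of the subtree that $W^+$ exists whenever $s\equiv\partial c$ modulo
$\bigoplus_uW_u$. If the subtree has no edges, then $s\in W_v$. Otherwise choose
a leaf $w\ne v$, with incident edge $e$. The congruence at $w$ says that
$\iota_{e,w}c_e\in W_w$. Use the observation to add $c_e$ to $W$. The congruence
now holds with $c-c_e$ in place of $c$, and this chain lies on a smaller
subtree. If $\sigma$ is an edge, first treat the image of $s$ at an endpoint,
and then apply the observation to $s$.

We can now construct $S^+$. An element of $H_0(S)$ is a finite sum of classes
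of elements at vertices. Expansions transport these along paths in $\TT$. So
after finitely many expansions, any given class is represented at any given
cell. Choose representatives $\sigma$ of the orbits on which $S'$ is nonzero,
and finite presentations of the modules $S'_\sigma$. Assign to each generator,
of class $x$ say, an element of $S_\sigma$ of class $h(x)$. For this assignment
to define a morphism, finitely many elements of $S$ must vanish. They express
the defining relations and the compatibility with the maps $\iota_{e,v}$. All
of them have class zero, so finitely many reductions finish the proof.
\end{proof}

\begin{lemma}\label{cert}
Let $\delta$ be a Sylvester dimension function on $\C G$ that agrees with
$\dim$ on modules induced from vertex stabilizers. Then
$\delta(H_0(S))\ge d(S)$ for every system $S$.
\end{lemma}

\begin{proof}
Let $W$ be an algebraic subsystem. Choose, equivariantly, homomorphisms
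$f_e:S_e\to S'_e$ of finitely presented modules with $\ker f_e^{(2)}=W_e$,
taking $S'_e=0$ when $S_e=0$. Put $C_e=\coker f_e$ and
$q=\sum'_e\dim C_e$. Let $S'_v$ be the pushout of the maps $S_{(v)}\to S_v$ and
$S_{(v)}\to S'_{(v)}$. This defines a system $S'$ and a morphism $S\to S'$.

The cokernel of $S_v\to S'_v$ is $C_{(v)}=\bigoplus_{e\ni v}C_e$. The kernel of
the corresponding map of completions is the image of $W_{(v)}$, which lies in
$W_v$. Therefore
\begin{align*}
\dim S'_e&=\dim S_e-\dim W_e+\dim C_e,\\
\dim S'_v&\ge\dim S_v-\dim W_v+\dim C_{(v)}.
\end{align*}
Summing, as in (\ref{twice}), gives $\chi(S')\ge\chi(S)-\chi(W)+q$.

The cokernel of $S\to S'$ has two copies of each $C_e$ at the vertices and one
at the edges. Its $H_0$ is thus $\bigoplus_eC_e$, and there is an exact sequence
$$
H_0(S)\longrightarrow H_0(S')\longrightarrow\bigoplus_eC_e\longrightarrow0.
$$
Modules induced from edge stabilizers are also induced from vertex stabilizers.
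Applying (\ref{ax}) to this sequence and to the presentation of $H_0(S')$, we
obtain
$$
\delta(H_0(S))\ge\delta(H_0(S'))-q\ge\chi(S')-q\ge\chi(S)-\chi(W).
\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}(1)]
A module induced from a vertex stabilizer is $H_0(S)$ for a system supported on
one orbit of vertices. For such a system, $d(S)=\dim H_0(S)$, as one sees by
taking $W=0$. This applies in particular to free modules of finite rank. By
Lemma \ref{lift}, every homomorphism between such free modules comes from a
morphism of systems. Taking cokernels shows that every finitely presented
module is of the form $H_0(S)$.

If $H_0(S')\cong H_0(S)$, Lemmas \ref{lift} and \ref{exact} give
$d(S)=d(S^+)\le d(S')$, and symmetry gives equality. So $d$ is a function of
the module $H_0(S)$. By Lemma \ref{lift}, each exact sequence
$M_1\to M_2\to M_3\to0$ of finitely presented modules comes from an exact
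sequence of systems. Lemma \ref{exact} now shows that $d$ is a Sylvester
dimension function. It is the least one of the required kind by Lemma
\ref{cert}.
\end{proof}

For part (2) we rewrite both optimization problems in terms of the edges alone.
In either problem we may take $W_v$ to be the image of $W_{(v)}$. Let $K_v$ be
the kernel of $S_{(v)}^{(2)}\to S_v^{(2)}$, an algebraic subspace. Then
$\dim W_v=\dim W_{(v)}-\dim(W_{(v)}\cap K_v)$. By (\ref{twice}), $-\chi(W)$
equals
\begin{equation}\label{psi}
\psi(W)=\sump_v\dim(W_{(v)}\cap K_v)-\sump_e\dim W_e.
\end{equation}
Since $\psi$ is continuous for $\dist$, we get
\begin{equation}\label{two}
\dim H_0(S)=\chi(S)+\max_W\psi(W),\qquad
d(S)=\chi(S)+\sup_{W_e\in\LL(S_e)}\psi(W).
\end{equation}
The maximum is over all invariant families of subspaces
$W_e\subset S_e^{(2)}$.

The next two lemmas concern groups $N\le H\le A$, with $N$ normal in $A$. Let
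$\widehat A$ be the amalgamated product of infinitely many copies of $A$ over
$H$, and identify $A$ with the first copy. Then $N$ is normal in $\widehat A$,
and $\widehat A/N$ is the corresponding amalgam of copies of $A/N$.
Permutations of the copies define automorphisms of $\widehat A$ that fix $H$
pointwise. Let $P$ be a finitely presented $\C H$-module.

\begin{lemma}\label{descent}
Suppose that $\widehat A/N$ is tight. If $L\in\LL(P\up\widehat A)$ is invariant
under permutations of the copies, then $L=L_0\up\widehat A$ for some
$L_0\in\LL(P)$.
\end{lemma}

\begin{proof}
Realize $P^{(2)}$ inside $\ell^2(H)^l$. The projection onto $L$ is then a matrix
over the von Neumann algebra of $\widehat A$, with Fourier coefficients
invariant under the permutations. By the normal form in an amalgam, each
element outside $H$ has an infinite orbit. The coefficients are square
summable, so they are supported on $H$. Thus $L=L_0\up\widehat A$ for a
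subspace $L_0$ of $P^{(2)}$. It remains to show that $L_0\in\LL(P)$.

The double $D=\widehat A*_H\widehat A$ is again an amalgam of infinitely many
copies of $A$ over $H$. So $D/N$ is tight. Apply Theorem \ref{tech}(1) to the
action of $D$ on the Bass--Serre tree of the double. The resulting function $d$
satisfies $d\le\dim$, with equality on modules induced from $N$. Its rank
function therefore dominates $\rk_D$ and agrees with it over $\C N$. Tightness
gives $d=\dim$ on $\C D$.

Given $\varepsilon>0$, choose $f:P\up\widehat A\to P'$ such that
$K=\ker f^{(2)}$ satisfies $\dist(K,L)<\varepsilon$. Consider the system for
$D$ with $P$ on the fundamental edge and a copy of $P'$ at each endpoint, both
structure maps being given by $f$. For a subspace $W$ of $P^{(2)}$, formula
(\ref{psi}) reads
$$
\psi(W)=2\dim\big((W\up\widehat A)\cap K\big)-\dim W
=\dim K-\dist(W\up\widehat A,K).
$$
In particular, $\psi(L_0)>\dim K-\varepsilon$. Since $d=\dim$, (\ref{two})
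provides $W\in\LL(P)$ with $\psi(W)>\dim K-\varepsilon$. Then
$\dist(W,L_0)<2\varepsilon$. As $\LL(P)$ is closed, it contains $L_0$.
\end{proof}

\begin{lemma}\label{induce}
Suppose that $\widehat A/N$ is tight. Then
$(W\up A)(\lambda)=W(\lambda)\up A$ for every subspace $W$ of $P^{(2)}$ and
every $\lambda\in(0,1)$.
\end{lemma}

\begin{proof}
Permutations of the copies preserve $W\up\widehat A$, the lattice
$\LL(P\up\widehat A)$, and dimensions. They therefore preserve the largest
maximizer $(W\up\widehat A)(\lambda)$. By Lemma \ref{descent}, this subspace is
$L_0\up\widehat A$ for some $L_0\in\LL(P)$. Induction gives embeddings
$$
\LL(P)\longrightarrow\LL(P\up A)\longrightarrow\LL(P\up\widehat A)
$$
that preserve the function being maximized. The largest maximizer in the third
lattice comes from the first. It is consequently the largest maximizer in all
three.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}(2)]
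Let $S$ be a system, and let $W$ be any invariant family of subspaces
$W_e\subset S_e^{(2)}$. For each $\lambda$, the subspaces
$W_e(\lambda)\in\LL(S_e)$ form an invariant family, because their construction
is canonical. Denote this family by $W^\lambda$.

For an endpoint $v$ of $e$, we have
$(W_e\up G_v)(\lambda)=W_e(\lambda)\up G_v$. This is trivial if $G_e=G_v$, and
follows from Lemma \ref{induce} otherwise. By (\ref{dsum}), it follows that
$W_{(v)}(\lambda)=W^\lambda_{(v)}$ for almost all $\lambda$. Since $K_v$ is
algebraic, Lemma \ref{HN} gives
$$
\dim(W_{(v)}\cap K_v)\le\int_0^1\dim(W^\lambda_{(v)}\cap K_v)\,d\lambda,
\qquad
\dim W_e=\int_0^1\dim W_e^\lambda\,d\lambda.
$$
Hence
\begin{equation}\label{average}
\psi(W)\le\int_0^1\psi(W^\lambda)\,d\lambda.
\end{equation}
By (\ref{two}), the integrand is at most $d(S)-\chi(S)$. Maximizing over $W$
gives $\dim H_0(S)\le d(S)$. The reverse inequality is in Lemma \ref{analytic}.
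\end{proof}

\section{Proofs of the main theorems}

We prove the Permanence Theorem first, and then a general form of the
Approximation Theorem.

\begin{proof}[Proof of Theorem \ref{B} (Permanence Theorem)]
Amenable groups are tight by Lemma \ref{amen}. In what follows, $G\to Q$ is an
epimorphism with kernel $N$, and $\rho\ge\rk_G$ is a Sylvester rank function
that agrees with $\rk_G$ over $\C N$. Observe that $\rho=\rk_G$ over the
preimage of any tight subgroup of $Q$.

If $Q$ is a directed union of tight groups, every matrix over $\C G$ is
supported in one such preimage. So $Q$ is tight. If $Q_1$ is normal in $Q$ and
both $Q_1$ and $Q/Q_1$ are tight, then $\rho=\rk_G$ over the kernel of
$G\to Q/Q_1$, and hence over $G$. This proves (1) and (2).

Next let $Q$ be free. Then $G$ acts on a Cayley tree of $Q$ with all
stabilizers equal to $N$. Theorem \ref{tech} gives $\dim_\rho\ge d=\dim$, that
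is, $\rho\le\rk_G$. So free groups are tight.

Finally, let $Q$ act without inversions on a tree, with tight vertex
stabilizers $Q_v$. Let $\widehat Q$ be the amalgam of infinitely many copies of
$Q_v$ over the stabilizer of an incident edge. Identifying the copies defines
an epimorphism $\widehat Q\to Q_v$. Its kernel meets no vertex stabilizer of
the Bass--Serre tree of $\widehat Q$ nontrivially, so it acts freely on that
tree and is a free group. Thus $\widehat Q$ is an extension of tight groups,
and is tight. Theorem \ref{tech}(2) therefore applies to the action of $G$
through $Q$. Since $\rho=\rk_G$ over every $G_v$, we again obtain
$\dim_\rho\ge d=\dim$. Hence $\rho=\rk_G$, which proves (3).
\end{proof}

Now let $\Gamma$ be a countable group and $G=\Gamma/R$. Let $u_m$ be
homomorphisms from $\Gamma$ to the unitary groups of finite von Neumann
algebras with faithful normal tracial states $\tau_m$. Write $\rk_m$ for the
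associated rank functions, given by the traces of range projections. Assume
that, as $m\to\infty$,
\begin{equation}\label{conv}
\rk_m(u_m(\gamma)-1)\to0\quad(\gamma\in R),\qquad
\tau_m(u_m(\gamma))\to0\quad(\gamma\notin R).
\end{equation}
This covers the regular representations of the groups $\pi_m$ in the
introduction, as well as sofic approximations. For a matrix $T$ over
$\C\Gamma$, let $\overline T$ be its image over $\C G$.

\begin{theorem}\label{tracial}
Let $N$ be a normal subgroup of $G$ such that $G/N$ is tight. Suppose that
\begin{equation}\label{limit}
\lim_{m\to\infty}\rk_m(u_m(T))=\rk_G(\overline T)
\end{equation}
for all matrices $T$ supported in the preimage of $N$ in $\Gamma$. This is
automatic if $N=1$. Then {\rm(\ref{limit})} holds for every matrix over
$\C\Gamma$. If $T$ is self-adjoint, the spectral density functions of $u_m(T)$
converge uniformly to that of $\overline T$.
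\end{theorem}

\begin{proof}
Fix a nonprincipal ultrafilter $\omega$, and put
$\rho(\overline T)=\lim_\omega\rk_m(u_m(T))$. Two lifts of $\overline T$ differ
by a matrix with entries in the ideal generated by the elements $\gamma-1$,
$\gamma\in R$. By (\ref{conv}), the rank of this difference tends to zero. So
$\rho$ is a well defined Sylvester rank function on $\C G$. It agrees with
$\rk_G$ over $\C N$ by hypothesis. If $N=1$, this follows from the uniqueness
of the rank function on $\C$.

Condition (\ref{conv}) also implies that $\tau_m(u_m(\gamma))\to1$ for
$\gamma\in R$. Thus, for any self-adjoint $B$ over $\C\Gamma$, the moments of
the spectral measure $\mu_m$ of $u_m(B)$ converge to those of the spectral
measure $\mu$ of $\overline B$. The supports are uniformly bounded, so
$\mu_m\to\mu$ weakly. In particular,
$\limsup\mu_m(\{0\})\le\mu(\{0\})$. Taking $B=TT^*$ gives $\rho\ge\rk_G$.
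Tightness of $G/N$ now gives $\rho=\rk_G$. Since $\omega$ was arbitrary,
(\ref{limit}) follows.

Let $T$ be self-adjoint and take $B=T$. Applying (\ref{limit}) to $T-\lambda$
shows that $\mu_m(\{\lambda\})\to\mu(\{\lambda\})$ for every real $\lambda$.
Weak convergence gives
$$
\limsup\mu_m((-\infty,\lambda])\le\mu((-\infty,\lambda]),\qquad
\liminf\mu_m((-\infty,\lambda))\ge\mu((-\infty,\lambda)).
$$
Together with convergence of the atoms, these show that the distribution
functions and their left limits converge at every point. For monotone functions
with a common total mass, this implies uniform convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} (Approximation Theorem)]
Take $G=\pi$, and let $u_m$ be the regular representation of $\pi_m$. Let $N$
be the given virtually locally indicable normal subgroup, with $N=1$ if
$\pi\in\HH$. By Theorem \ref{B}, $\pi/N$ is tight.

We check the hypothesis on $N$. By \cite[Theorem 1.5]{JL}, if quotients of a
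finitely generated free group converge, in the sense of the introduction, to a
virtually locally indicable group, then the von Neumann ranks of every complex
group ring matrix converge. A matrix supported in the preimage of $N$ is
supported in a finitely generated subgroup of that preimage. The images of this
subgroup in the $\pi_m$ converge to its image in $N$, and ranks are unchanged by
induction. So the cited theorem gives (\ref{limit}) for such matrices.

The combinatorial Laplacians of $Y_m$ and $Y$ in degree $j$ are the images of
one self-adjoint matrix over $\mathbb Z\Gamma$. Theorem \ref{tracial} gives
uniform convergence of $F_{j,m}$ to $F_j$. The values at $0$ are the $L^2$ Betti
numbers.
\end{proof}

\section{On the twisting and algebraic eigenvalue conjectures}

Fix an automorphism $\theta$ of $\C$. For a representation $V$ of $G$ of
dimension $r\ge1$, put $\Phi M=V\otimes M^\theta$. This functor is exact,
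preserves finite presentation, and commutes with induction from subgroups. In
particular, it takes systems to systems and commutes with $H_0$. Call $G$
\emph{regular} for $V$ if $\dim\Phi M=r\dim M$ for all finitely presented $M$.
Regularity passes to subgroups.

Suppose that $G$ is regular. For a homomorphism $f:P\to P'$ of finitely
presented modules,
$$
\dim\ker f^{(2)}=\dim P-\dim P'+\dim\coker f.
$$
So $\Phi$ multiplies the dimensions of kernels by $r$. Applying this also to
pairs $(f,f')$ shows that it multiplies distances between kernels by $r$.
Consequently, the rule $\Phi(\ker f^{(2)})=\ker(\Phi f)^{(2)}$ is well defined.
It preserves intersections and sums, by their descriptions in Section 1. By
completeness, it extends to an isomorphism of $\LL(P)$ onto a closed sublattice
$\Phi\LL(P)$ of the subspaces of $(\Phi P)^{(2)}$. This isomorphism multiplies
dimensions by $r$, and commutes with direct sums and with induction between
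regular groups.

\begin{proof}[Proof of Theorem \ref{C} (Twisting Theorem)]
Let $\mathcal K$ consist of those $Q\in\HH$ with the following property. For
every epimorphism $G\to Q$ and every $V$, regularity of the kernel $N$ implies
regularity of $G$. The trivial group is regular, so the first assertion will
follow from $\mathcal K=\HH$. Clearly $\mathcal K$ is closed under extensions
and directed unions.

Let $Q$ be amenable. The isomorphism $V\otimes\C G\cong(\C G)^r$ given by
$\xi\otimes g\mapsto(g^{-1}\xi)\,g$ takes $V\otimes\C[G_F]$ to $\C[G_F]^r$.
Thus $(\Phi T)_F$ is identified with $\Phi(T_F)$. If $N$ is regular,
(\ref{fol}) shows that $\dim\ker(\Phi T)^{(2)}=r\dim\ker T^{(2)}$. So
$Q\in\mathcal K$.

Now let $Q$ act without inversions on a tree, with vertex stabilizers in
$\mathcal K$, and suppose that $N$ is regular. Then all stabilizers in $G$ are
regular. For an edge $e$ with endpoint $v$, let $\widehat G_v$ be the amalgam of
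infinitely many copies of $G_v$ over $G_e$. It acts on $V$ through the map
$\widehat G_v\to G_v$ identifying the copies. We show that $G$ is regular under
the additional assumption
\begin{equation}\label{extra}
G_e=G_v\quad\text{or}\quad\widehat G_v\text{ is regular, for each such pair.}
\end{equation}

Let $S$ be a system. We repeat the proof of Theorem \ref{tech}(2) for $\Phi S$,
applying Lemma \ref{HN} to the lattices $\Phi\LL(P)$. The kernel at $v$ is
$\Phi K_v$, which belongs to $\Phi\LL(S_{(v)})$. The proof of (\ref{dsum}) is
unchanged. It remains to check the analogue of Lemma \ref{induce} when
$G_e\ne G_v$. For a subspace $W$ of $(\Phi S_e)^{(2)}$, the largest maximizer
$(W\up\widehat G_v)(\lambda)$ has the form $\Phi L$ for a unique
$L\in\LL(S_e\up\widehat G_v)$. Permutations of the copies commute with $\Phi$,
so $L$ is invariant under them. The group $\widehat G_v/N$ is an extension with
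free kernel and quotient $Q_v$, and is tight by Theorem \ref{B}. By Lemma
\ref{descent}, $L$ is induced from $\LL(S_e)$. The rest of the proof of Lemma
\ref{induce} then applies as written.

Thus (\ref{average}) holds for $\Phi S$, with $W_e^\lambda\in\Phi\LL(S_e)$. The
maximum of $\psi$ for $\Phi S$ is therefore its supremum over the families
$(\Phi L_e)$ with $L_e\in\LL(S_e)$. For such a family,
$\psi(\Phi L)=r\psi(L)$. Also $\chi(\Phi S)=r\chi(S)$. By (\ref{two}) and
Theorem \ref{tech}(2),
$$
\dim\Phi H_0(S)=r\,d(S)=r\dim H_0(S).
$$
So $G$ is regular, under assumption (\ref{extra}).

If $Q$ is free and acts on its Cayley tree, (\ref{extra}) holds because all
stabilizers equal $N$. Hence free groups belong to $\mathcal K$. For a general
action as above, it follows that $\widehat G_v/N\in\mathcal K$, since this
group is an extension with free kernel and quotient $Q_v$. So $\widehat G_v$ is
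regular, and (\ref{extra}) always holds. This proves that $\mathcal K=\HH$.

Finally, let $T$ be an $n\times n$ matrix over $\overline{\mathbb Q}G$, and
suppose that it has a transcendental eigenvalue $\lambda$. Every transcendental
number is $\theta(\lambda)$ for some automorphism $\theta$ of $\C$ fixing
$\overline{\mathbb Q}$. By the first assertion, with $V$ trivial, all these
numbers are eigenvalues of $T$, with eigenspaces of the same positive
dimension. But eigenspaces for distinct scalars are independent submodules of
$\mathcal U(G)^n$, so their dimensions sum to at most $n$. This is a
contradiction.
\end{proof}

Our arguments give no rate of convergence and no estimate for the spectral
density function near zero. In particular, we do not prove that coverings with
group in $\HH$ are of determinant class, which would extend the second theorem
of \cite{DM}. Theorem \ref{A} itself has no analogue for Fuglede--Kadison
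determinants: these can fail to converge even for the Heisenberg group
\cite{K}.

\end{document}
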